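\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage,hyperref}
\theoremstyle{definition}\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{proposition}[Definition]{Proposition}
\newtheorem{lemma}[Definition]{Lemma}
\newtheorem{corollary}[Definition]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\aut}[1]{\mathrm{Aut}(#1)}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\T}[1]{\mathcal{#1}}
\newcommand{\rev}[1]{\overleftarrow{#1}}

\begin{document}

\title{Automorphisms of the two-sided shift and higher rank lattices: obstructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The automorphism group of a full two-sided shift has a very rich collection of subgroups, and few restrictions on them are known. In particular, it has been open whether the groups $\SL_N(\Z)$, $N\ge 3$, can act faithfully by automorphisms of a shift.

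We prove that for $N\ge 15$ they cannot: every homomorphism from a finite index subgroup of $\SL_N(\Z)$ to the automorphism group of a one-dimensional subshift has finite image. No hypothesis is placed on the subshift.

We deduce this from an analogue of Zimmer's conjecture for subshifts. An irreducible cocompact lattice in a product of at least two higher rank real simple Lie groups acts on a subshift, by automorphisms, only through a finite quotient. The corresponding statement in positive characteristic is false.
\end{abstract}

\section{Introduction}

The articles \cite{BBCO,Olukoya} place the group $\aut{X_n^{\Z},\sigma_n}$ of automorphisms of the full two-sided shift inside the theory of the Higman--Thompson groups $G_{n,r}$. Its quotient by the shift is a subgroup $\T{L}_n$ of $\mathrm{Out}(G_{n,n-1})$, and the group itself embeds in $\aut{G_{n,r}}$. Such embeddings matter because $\aut{X_n^{\Z},\sigma_n}$ contains so many groups: finite groups, free groups, graph groups and surface groups, among others \cite{Hedlund,BLR,KimRoush}. The problem of determining its subgroups goes back to \cite{BLR,KimRoush}.

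The present article is about groups which do not occur. The standard restrictions are countability, residual finiteness, and a bound on the complexity of the word problem (see \cite{BLR,Salo}). The groups $\SL_N(\Z)$ satisfy all three. Cyr, Franks, Kra and Petite \cite{CFKP} use distortion to show that, for $N\ge3$, they do not embed in $\aut{X}$ when the subshift $X$ has zero entropy. They remark that they can exclude no shift of positive entropy, and ask what happens there \cite[Question 5.3]{CFKP}. Callard and Salo \cite{CallardSalo} construct distorted automorphisms of the full shift, and raise the question again in that setting.

Our first result settles the matter in large rank.

\begin{Theorem}\label{thm:SL}
Let $N\ge 15$, let $\Lambda$ be a finite index subgroup of $\SL_N(\Z)$, and let $X$ be a subshift. Every homomorphism $\Lambda\to\aut{X}$ has finite image.
\end{Theorem}

To our knowledge, no subgroup of any $\mathrm{GL}_N(\Z)$ was previously known not to embed in $\aut{X_2^{\Z},\sigma_2}$. Our method does not reach the cases $3\le N\le 14$, which include the group $\SL_3(\Z)$ named in the questions above. Theorem~\ref{thm:SL} follows from our main result.

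\begin{Theorem}\label{thm:main}
Let $G=G_1\times\dots\times G_k$, where $k\ge2$ and each $G_i$ is a connected simple real Lie group with finite centre and real rank at least $2$. Let $\Gamma$ be an irreducible cocompact lattice in $G$ and let $X$ be a subshift. Every homomorphism $\Gamma\to\aut{X}$ has finite image.
\end{Theorem}

It is essential that the groups are real. The group $\SL_N(\mathbb{F}_p[t,t^{-1}])$ acts faithfully on the full shift $(\mathbb{F}_p^N)^{\Z}$ by linear cellular automata, and for large $N$ it contains irreducible cocompact lattices in products of two higher rank groups over local fields. Thus neither higher rank nor property (T) is in itself an obstruction.

We also have the following consequence for the groups of \cite{BBCO,Olukoya}.

\begin{corollary}\label{cor:Ln}
Let $\Delta$ be a group $\Lambda$ or $\Gamma$ as above. Every homomorphism from $\Delta$ to $\T{L}_n$, or to the stabilised automorphism group $\bigcup_{j\ge1}\aut{X,\sigma^j}$ of a subshift, has finite image.
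\end{corollary}

We sketch the proof of Theorem~\ref{thm:main}. Suppose that a factor of $G$ can carry information along the shift at positive speed. We follow a pair of points whose last disagreement, the \emph{front}, moves at the maximal speed. A real flow can be delayed by an arbitrarily small amount, and we combine this with mixing to show that only a negligible density of information travels at nearly maximal speed. Hence almost nothing accompanies the front. On the other hand, the position of the front is an integer while time is real. Property (T) of the other factors turns this discrepancy into a real parameter which does accompany the front, and whose first $n$ digits can be read within distance $O(n)$ of it. This is a contradiction.

The outer frame of the argument is that of Brown, Fisher and Hurtado's work on Zimmer's conjecture \cite{BFH}: one shows that growth is subexponential by averaging a measure with a non-zero exponent, and concludes with strong property (T). The middle of their proof uses the dimension of a manifold, and we replace it entirely. Propagation speeds and directional entropy for cellular automata are due to Shereshevsky \cite{Shereshevsky} and Milnor \cite{Milnor}, and the cocycle on asymptotic pairs is used by Tamuz \cite{Tamuz}. Section~\ref{sec:stationary} uses the entropy calculus of random walks \cite{KV}, in the spirit of Ledrappier's invariance principle \cite{Ledrappier}. The regularisation in Section~\ref{sec:edge} is modelled on the norms of Rota and Strang \cite{RotaStrang}.

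Section~\ref{sec:prelim} fixes notation and states the results we quote. In Section~\ref{sec:front} we construct a fastest front, and in Section~\ref{sec:stationary} we give a criterion for a stationary measure to be invariant. Section~\ref{sec:edge} contains the estimate on information moving at nearly maximal speed. In Section~\ref{sec:zero} we show that the speed is zero. Section~\ref{sec:finite} deduces the results above and ends with some questions.

\section{Preliminaries}\label{sec:prelim}

Throughout, $G$ and $\Gamma$ are as in Theorem~\ref{thm:main}. Maps act on the left, and logarithms are to base $2$.

\subsection{Subshifts and fronts}

Let $A$ be a finite alphabet and let $\sigma$ be the shift on $A^{\Z}$, given by $(\sigma x)_i=x_{i+1}$. A \emph{subshift} is a closed set $X\subseteq A^{\Z}$ with $\sigma X=X$, and $\aut{X}$ is the group of homeomorphisms of $X$ commuting with $\sigma$. We fix a homomorphism $\Gamma\to\aut{X}$. We assume that $X$ is infinite, as otherwise there is nothing to prove. The group $\Gamma$ acts diagonally on the subshift $Y=X\times X$, whose alphabet is $A^2$. Put $\kappa=\log|A^2|$.

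The \emph{range} $\rho(\gamma)$ of $\gamma\in\Gamma$ is the least $R\ge0$ such that $x_{[-R,R]}$ determines both $(\gamma x)_0$ and $(\gamma^{-1}x)_0$. It is finite by the Curtis--Hedlund--Lyndon theorem \cite{Hedlund}.

\begin{Definition}
A \emph{front} is a point $z=(x,x')\in Y$ such that $x_0\ne x'_0$ and $x_i=x'_i$ for all $i>0$. Write $Z$ for the set of fronts. For $\gamma\in\Gamma$ and $z\in Z$, let $\beta(\gamma,z)$ be the last index at which $\gamma x$ and $\gamma x'$ differ. Set
\[
\gamma\cdot z=\sigma^{\beta(\gamma,z)}\gamma z,\qquad r(\gamma)=\max_{z\in Z}\beta(\gamma,z).
\]
\end{Definition}

The set $Z$ is compact, and it is non-empty because $X$ is infinite. We have $|\beta(\gamma,z)|\le\rho(\gamma)$, and $\beta(\gamma,z)$ is determined by $z_{[-2\rho(\gamma),2\rho(\gamma)]}$. The formula above defines an action of $\Gamma$ on $Z$ for which $\beta$ is a cocycle. Consequently $r$ is subadditive and $r(\gamma)+r(\gamma^{-1})\ge0$. Moreover, for $y$ in $X$ or in $Y$ and $i\in\Z$,
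\begin{equation}\label{eq:halfline}
y_{[i,\infty)}\ \text{ determines }\ (\gamma y)_{[i+r(\gamma),\infty)}.
\end{equation}
Reversing all sequences gives an action of $\Gamma$ on the \emph{mirror} subshift $\rev{X}$. We write $\rev{r}$ for the function $r$ of this action.

\subsection{Lattices and suspensions}

Write $G=G_1\times L$, where $L=G_2\times\dots\times G_k$. Let $K$ be a maximal compact subgroup of $G_1$, and let $\ell(g)$ be the distance between $K$ and $gK$ in the symmetric space $G_1/K$. The function $\ell$ is subadditive and $K$-bi-invariant.

Let $\Omega=G/\Gamma$, with its Haar probability measure. Choose a Borel section $\varsigma:\Omega\to G$ with relatively compact image and $\varsigma(\Gamma)=1$, and put
\[
c(g,\omega)=\varsigma(g\omega)^{-1}g\,\varsigma(\omega)\in\Gamma .
\]
This cocycle takes finitely many values as $g$ ranges over a compact set. The group $G$ acts on $\Omega\times Y$ and on $\Omega\times Z$ by
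\[
g(\omega,y)=(g\omega,c(g,\omega)y),\qquad g(\omega,z)=(g\omega,c(g,\omega)\cdot z).
\]
The first action commutes with $\sigma$, which acts on the second coordinate. For $\xi=(\omega,z)\in\Omega\times Z$ we write $\beta(g,\xi)=\beta(c(g,\omega),z)$.

For $W=Y$ or $Z$, let $\T{M}(W)$ be the set of probability measures on $\Omega\times W$ whose first marginal is Haar measure. Give it the weak topology defined by the test functions $L^1(\Omega;C(W))$. It is compact, convex and metrisable, and $G$ acts on it continuously by affine maps.

Fix a symmetric probability measure $\mu_L$ on $L$ with a continuous, compactly supported density which is positive at the identity. We use the following facts.

\begin{enumerate}[label={\bfseries F\arabic*}]
\item\label{F1} The group $L$ acts ergodically on $\Omega$, since $\Gamma$ is irreducible \cite{Morris}.
\item\label{F2} The group $L$ has property (T) \cite{BHV}. Hence there is $\lambda>0$ such that, in every unitary representation $\pi$ of $L$, the operator $\pi(\mu_L)^n$ is within $2^{-\lambda n}$ of the projection onto the invariant vectors. Also, every measurable locally bounded $1$-cocycle of $\pi$ is a coboundary.
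\item\label{F3} (Cowling \cite{Cowling}.) For each $\zeta>0$ there is $t_\zeta$ with the following property. If $\pi$ is a unitary representation of $G_1$ without non-zero invariant vectors, $v,v'$ are $K$-fixed, and $\ell(g)\ge t_\zeta$, then $|\langle\pi(g)v,v'\rangle|\le\zeta\|v\|\|v'\|$.
\item\label{F4} (Strong property (T), \cite{Lafforgue} and \cite[Theorem 1.3]{delaSalle}.) Let $|\cdot|$ be a word length on $\Gamma$. There are positive probability measures $\mu_n$, supported on $\{|\gamma|\le n\}$, with the following property. If $\pi$ is a representation of $\Gamma$ on a Hilbert space with $\|\pi(\gamma)\|\le2^{o(|\gamma|)}$, then $\pi(\mu_n)$ converges in norm, exponentially fast, to a projection onto the invariant vectors.
\end{enumerate}

\subsection{Entropy}

We use conditional entropy $H(\cdot\mid\cdot)$ and conditional mutual information $I(\cdot\,;\cdot\mid\cdot)$ as in \cite{Downarowicz}. All $\sigma$-algebras are taken modulo null sets. Conditioning on $\omega$ means conditioning on the whole first coordinate.

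We call $\T{A}_0\supseteq\T{A}_1$ a \emph{finite extension} if $\T{A}_0$ is generated by $\T{A}_1$ and a finite partition. An intermediate $\sigma$-algebra splits a finite extension into two finite extensions. The \emph{information function} $\mathbf{i}(\T{A}_0\mid\T{A}_1)$ is minus the logarithm of the conditional probability, given $\T{A}_1$, of the cell containing the point. It does not depend on the partition, and its mean is $H(\T{A}_0\mid\T{A}_1)$.

If $P$ and $Q$ are finite partitions of $\Omega\times Y$ whose cells are finite unions of products of Borel sets with clopen sets, then $\nu\mapsto H_\nu(P\mid\omega,Q)$ is concave and upper semicontinuous on $\T{M}(Y)$.

For an invertible measure preserving map $S$ and a finite partition $P$, write $P^{S,N}=\bigvee_{|j|\le N}S^{-j}P$.

\begin{lemma}\label{lem:rate}
Let $\T{U}$ be an $S$-invariant $\sigma$-algebra. Then $H(P^{S,N}\mid\T{U})/(2N+1)$ converges to its infimum $h(P\mid\T{U})$. If $V$ is a random variable with $V\circ S=V$, then $h(P\mid\T{U},V)=h(P\mid\T{U})$.
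\end{lemma}
\begin{proof}
The first statement follows from subadditivity. If $V$ takes finitely many values, then conditioning on it changes $H(P^{S,N}\mid\T{U})$ by at most $H(V)$. The general case follows by martingale convergence, since $h(P\mid\T{U})=H(P\mid\T{U}\vee\bigvee_{j\ge1}S^{-j}P)$.
\end{proof}

\section{A fastest front}\label{sec:front}

\begin{Definition}
The \emph{speed} of $G_1$ is
\[
s=\limsup_{g\to\infty \text{ in } G_1}\ \frac{1}{\ell(g)}\max_{\omega\in\Omega}\max\{r(c(g,\omega)),\rev{r}(c(g,\omega))\}.
\]
\end{Definition}

By subadditivity, $0\le s<\infty$. For each $\varepsilon>0$ there is a positive integer $C_\varepsilon$ such that
\begin{equation}\label{eq:speed}
r(c(g,\omega)),\ \rev{r}(c(g,\omega))\ \le\ (s+\varepsilon)\ell(g)+C_\varepsilon\qquad(g\in G_1,\ \omega\in\Omega).
\end{equation}

\begin{Theorem}\label{thm:speed}
The speed of $G_1$ is zero.
\end{Theorem}

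The proof is completed in Section~\ref{sec:zero}. Until then we suppose that $s>0$. Replacing $X$ by its mirror if necessary, we also suppose that the upper limit defining $s$ is attained by $r$.

\begin{lemma}\label{lem:equi}
For continuous $f$ on $\Omega$, the functions $\omega\mapsto\int f(l\omega)\,d\mu_L^{*n}(l)$ converge uniformly to $\int f$.
\end{lemma}
\begin{proof}
They converge in $L^2$ by \ref{F1} and \ref{F2}. They are equicontinuous along $G_1$ because $G_1$ commutes with $L$, and along $L$ because $\mu_L$ has a continuous density.
\end{proof}

\begin{proposition}\label{prop:front}
There are an $\R$-diagonalisable one-parameter subgroup $(a^t)$ of $G_1$ with $\ell(a^t)=|t|$, and a measure $m\in\T{M}(Z)$, such that $m$ is $(a^t)$-invariant and $\mu_L$-stationary, and $\int\beta(a^t,\xi)\,dm(\xi)=st$.
\end{proposition}
\begin{proof}
In this proof $C$ denotes constants independent of $t>0$. The function $\bar r(g)=\max_\omega r(c(g,\omega))$ is subadditive and locally bounded. By the Cartan decomposition there are unit vectors $v_j\to v$ in a Cartan subspace, and $T_j\to\infty$, with $\bar r(\exp T_jv_j)/T_j\to s$. Put $a^t=\exp tv$. For fixed $t$ and large $j$ we have $\bar r(\exp tv_j)\le\bar r(a^t)+C$. Cutting $\exp T_jv_j$ into pieces of length $t$ gives $\bar r(a^t)\ge st-C$.

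Put $f_t(\omega)=r(c(a^t,\omega))$. We claim that
\begin{equation}\label{eq:haar}
\int f_t(\omega)\,d\omega\ge st-C .
\end{equation}
By the cocycle identity, $|f_t(g\omega)-f_t(\omega)|\le C$ whenever $g$ and $a^tga^{-t}$ lie in a fixed compact neighbourhood of $1$. Hence, by convolution, there is a continuous function $\tilde f_t$ within $C$ of $f_t$. Given $j\ge1$, choose $\omega$ with $f_{jt}(\omega)\ge sjt-C$. Since $L$ commutes with $(a^t)$, for $l\in L$ we have
\[
sjt-C\le f_{jt}(l\omega)+C(l)\le\sum_{0\le i<j}f_t(la^{it}\omega)+C(l),
\]
where $C(l)$ is locally bounded and independent of $j$. Integrate against $\mu_L^{*n}$, divide by $j$, and let $j\to\infty$. This gives
\[
st\le\max_{\omega}\int\tilde f_t(l\omega)\,d\mu_L^{*n}(l)+C .
\]
Letting $n\to\infty$ and using Lemma~\ref{lem:equi} proves \eqref{eq:haar}.

Choose a Borel map $z_t:\Omega\to Z$ with $\beta(c(a^t,\omega),z_t(\omega))=f_t(\omega)$. Let $m^{(t)}\in\T{M}(Z)$ be the law of $(\omega,z_t(\omega))$. By \eqref{eq:haar} and the cocycle identity, the integral of $\beta(a^1,\cdot)$ against $t^{-1}\int_0^ta^um^{(t)}\,du$ is at least $s-O(1/t)$. A limit point of these averages is $(a^t)$-invariant. For an invariant measure the integral of $\beta(a^t,\cdot)$ is linear in $t$, and it is at most $st$ for $t>0$ by \eqref{eq:speed}. So the set of $(a^t)$-invariant measures in $\T{M}(Z)$ for which this integral is $st$ is non-empty. It is compact and convex. It is also $L$-invariant, because
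\begin{equation}\label{eq:commute}
\beta(a^t,l\xi)-\beta(a^t,\xi)=\beta(l,a^t\xi)-\beta(l,\xi)\qquad(l\in L).
\end{equation}
It therefore contains a $\mu_L$-stationary measure.
\end{proof}

We fix $(a^t)$ and $m$ from now on. The function $\beta(a^T,\cdot)$ has mean $sT$, and by \eqref{eq:speed} it is bounded above by $sT+o(T)$. Hence
\begin{equation}\label{eq:L1}
\int|\beta(a^T,\xi)-sT|\,dm(\xi)=o(T)\qquad(T\to\infty).
\end{equation}

\section{Traces and stationary measures}\label{sec:stationary}

Let $W=Y$ or $Z$. Write $P_N$ for the partition of $\Omega\times W$ according to the symbols in positions $[-N,N]$, and $P_N(\xi)$ for the cell containing $\xi$. For every compact subset of $G$ there is $R\ge1$ such that, for $g$ in that subset and all $N$,
\begin{equation}\label{eq:window}
g,\ \omega\text{ and }P_{N+R}(\xi)\ \text{ determine }\ P_N(g\xi)\text{ and }P_N(g^{-1}\xi).
\end{equation}

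\begin{Definition}
Let $\T{S}$ be the group $\langle\sigma\rangle$ acting on $\Omega\times Y$, or the group $(a^t)$ acting on $\Omega\times Z$. An $\T{S}$-invariant measure $\nu\in\T{M}(W)$ is \emph{traceable} by $\T{S}$ if, for every $\eta>0$, there are $S\in\T{S}$ and $w\ge0$ with
\[
\liminf_{N\to\infty}\frac1N H_\nu(P_N\mid\omega,P_w^{S,N})\le\eta .
\]
\end{Definition}

In words, a long window can almost be recovered by watching a short one for a comparable time. Every $\sigma$-invariant measure is traceable by $\langle\sigma\rangle$, since $P_0^{\sigma,N}=P_N$.

\begin{lemma}\label{lem:stiff}
Let $\mu$ be a compactly supported probability measure on a subgroup of $G$ which commutes with $\T{S}$. If $\nu\in\T{M}(W)$ is traceable by $\T{S}$ and $\mu$-stationary, then $g\nu=\nu$ for all $g$ in the support of $\mu$.
\end{lemma}
\begin{proof}
Let $\xi_0,g_1,g_2,\dots$ be independent, with $\xi_0$ of law $\nu$ and each $g_j$ of law $\mu$. Put $\xi_j=g_j\xi_{j-1}$ and let $\omega_j$ be its first coordinate. Each $\xi_j$ has law $\nu$. Fix $i\ge0$ and set $\iota=I(P_i(\xi_1);g_1\mid\omega_1)$.

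Take $R$ as in \eqref{eq:window} for the support of $\mu$. For large $N$ put $n=\lfloor(N-i)/R\rfloor$ and $\mathbf{g}=(g_1,\dots,g_n)$. Given $\omega_n,g_{j+1},\dots,g_n$, the cell $P_N(\xi_n)$ determines $P_i(\xi_j)$. Also $g_{j+1},\dots,g_n$ are independent of $(\xi_j,g_j)$. The chain rule therefore gives
\begin{equation}\label{eq:lower}
I(P_N(\xi_n);\mathbf{g}\mid\omega_n)=\sum_{j=1}^nI(P_N(\xi_n);g_j\mid\omega_n,g_{j+1},\dots,g_n)\ge n\iota .
\end{equation}

Given $\eta>0$, take $S$ and $w$ from the definition of traceability. The map $(\xi_0,\mathbf{g})\mapsto(S\xi_0,\mathbf{g})$ preserves the joint law, fixes $\mathbf{g}$, and sends $\xi_n$ to $S\xi_n$. By Lemma~\ref{lem:rate},
\[
I(P_w^{S,N}(\xi_n);\mathbf{g}\mid\omega_n)\le H_\nu(P_w^{S,N}\mid\omega)-(2N+1)h_\nu(P_w\mid\omega)=o(N).
\]
Thus the left side of \eqref{eq:lower} is at most $H_\nu(P_N\mid\omega,P_w^{S,N})+o(N)$, and so $\iota/R\le\eta$. Hence $\iota=0$ for every $i$. Since Haar measure is invariant, $\omega_1$ is independent of $g_1$. It follows that $\xi_1$ is independent of $g_1$, which says that $g\nu=\nu$ for $\mu$-almost every $g$. Finally, the stabiliser of $\nu$ is closed.
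\end{proof}

\begin{corollary}\label{cor:bulk}
A measure $\nu\in\T{M}(Y)$ which is invariant under $\sigma$ and $a^1$ is invariant under $G_1$.
\end{corollary}
\begin{proof}
Let $U$ be the horospherical subgroup of those $u\in G_1$ with $a^{-n}ua^n\to1$ as $n\to\infty$. Let $u_0,u_1,\dots$ be independent and uniformly distributed in a closed ball about $1$ in $U$. The product $u_\infty=u_0(a^{-1}u_1a^1)(a^{-2}u_2a^2)\cdots$ converges and is uniformly bounded. The average $\bar\nu=\Ex[u_\infty\nu]$ is $\sigma$-invariant, and it is stationary for the law of $u_0a^{-1}$. By Lemma~\ref{lem:stiff} it is invariant under $a^1$ and $U$. Therefore
\[
\bar\nu=a^{-n}\bar\nu=\Ex[a^{-n}u_\infty a^n\nu]\longrightarrow\nu ,
\]
and so $\nu$ is $U$-invariant. The same argument applies to the opposite horospherical subgroup, and the two subgroups generate $G_1$.
\end{proof}

\section{Information at the maximal speed}\label{sec:edge}

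For $g\in G_1$ and $u\in\R$, let $\T{F}(g,u)$ be the $\sigma$-algebra on $\Omega\times Y$ generated by $\omega$ and the symbols $(c(g,\omega)y)_i$ with $i\ge u$. By \eqref{eq:halfline} and \eqref{eq:speed}, the algebra $\T{F}(1,0)$ contains $\T{F}(a^T,sT+o(T))$. In this section we show that the symbols just behind position $sT$ carry very little further entropy.

\begin{proposition}\label{prop:edge}
For every $\eta>0$ there are $T>0$ and an integer $q$, with $0<q<sT$, such that every $\nu\in\T{M}(Y)$ invariant under $\sigma$ and $G_1$ satisfies
\[
\limsup_{n\to\infty}\frac1nH_\nu\big(\T{F}(a^{nT},nq)\mid\T{F}(1,0)\big)\le\eta(sT-q).
\]
The same $T$ and $q$ serve for the mirror subshift and the flow $(a^{-t})$.
\end{proposition}

We need an inequality which says, roughly, that the information common to two extensions lives where both are informative.

\begin{lemma}\label{lem:overlap}
Let $\T{A}_0\supseteq\T{A}_1$ and $\T{B}_0\supseteq\T{B}_1$ be finite extensions with $\T{B}_0\subseteq\T{A}_0$ and $\T{B}_1\subseteq\T{A}_1$. Put
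\[
J=\mathbf{i}(\T{A}_0\mid\T{A}_1)+\Ex\big[\mathbf{i}(\T{A}_0\mid\T{A}_1)\mid\T{A}_1\big],\qquad J'=\mathbf{i}(\T{B}_0\mid\T{B}_1).
\]
Then, for every integer $b\ge1$,
\[
H(\T{B}_0\mid\T{A}_1)\le(b+3)\,\Ex\big[\min(J,J')\,1_{\{J'\ge1\}}\big]+(b+1)2^{-b}\,\Ex J'.
\]
\end{lemma}
\begin{proof}
Take a finite partition generating $\T{B}_0$ over $\T{B}_1$. Let $p_j$ and $q_j$ be the conditional probabilities of its $j$th cell given $\T{A}_1$ and $\T{B}_1$ respectively. Relabel the cells, $\T{B}_1$-measurably, so that $q_0$ is the largest $q_j$. We must bound the mean of $e=\sum_jp_j\log(1/p_j)$. On the $j$th cell we have
\[
J\ge\log(1/p_j),\qquad J\ge e,\qquad J'=\log(1/q_j),
\]
and $J'\ge1$ if $j\ne0$. Let $M$ be the conditional expectation, given $\T{A}_1$, of $\min(J,J')1_{\{J'\ge1\}}$.

If $j\ne0$ and $p_j\ge2^{-b}q_j$, then $\log(1/p_j)\le(b+1)\min(J,J')$ on the $j$th cell. These terms contribute at most $(b+1)M$ to $e$.

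If $j\ne0$ and $p_j<2^{-b}q_j$, then $p_j\log(1/p_j)\le(b+1)2^{-b}q_j\log(1/q_j)$, because $x\log(1/x)$ increases on $[0,1/4]$. These terms contribute at most $(b+1)2^{-b}\Ex J'$ to the mean of $e$.

It remains to show that $p_0\log(1/p_0)\le2M$. If $p_0\ge1/2$, then $\min(J,J')\ge1$ on all the other cells, so $p_0\log(1/p_0)\le2(1-p_0)\le2M$. If $p_0<1/2$, then the other cells have total conditional probability at least $1/2$, and on them $\min(J,J')\ge\min(e,1)\ge p_0\log(1/p_0)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
\emph{Constants.} Put $B=4\kappa$. Choose an integer $b\ge1$, then $\zeta>0$ and $\delta>0$ with $1/\delta$ an integer, so that
\begin{equation}\label{eq:constants}
(b+3)(2B^2\delta+3\zeta B)+(b+1)2^{-b}B\le\eta/4 .
\end{equation}
Choose a positive integer $d\ge2st_\zeta$, with $t_\zeta$ as in \ref{F3}. Choose $\varepsilon\in(0,s)$ so small that $s'=s+\varepsilon$ satisfies $s(4d+\delta)/s'\ge4d+\delta/2$, and write $C=C_\varepsilon$. Finally choose a positive integer $p$ with $C\kappa\le p\eta\delta/4$ and $4dp\ge C$. Set
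\[
q=4dp,\qquad T=(q+p\delta)/s',
\]
so that $sT-q\ge p\delta/2$. Of the action on $X$, these choices use only \eqref{eq:speed} and $\kappa$. They therefore serve equally for the mirror and $(a^{-t})$.

We first show that every ergodic $G_1$-invariant probability measure on $\Omega\times Y$ satisfies
\begin{equation}\label{eq:ergodic}
H\big(\T{F}(a^T,q)\mid\T{F}(1,0)\big)\le\eta(sT-q).
\end{equation}
Fix such a measure. It need not be $\sigma$-invariant.

\emph{Removing the additive constant.} For $g\in G_1$ and $u\in\R$, define
\[
\T{E}(g,u)=\bigvee_{g'\in G_1}\T{F}\big(g'g,\,u+s'\ell(g')\big).
\]
These algebras decrease with $u$, and have the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{Ea} $\T{F}(g,u)\subseteq\T{E}(g,u)\subseteq\T{F}(g,u-C)$, by \eqref{eq:halfline} and \eqref{eq:speed}.
\item\label{Eb} $\T{E}(g'g,u+s'\ell(g'))\subseteq\T{E}(g,u)$, since $\ell$ is subadditive.
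\item\label{Ec} $\T{E}(g,u)=g^{-1}\T{E}(1,u)$, and $\T{E}(1,u)$ is $K$-invariant.
\end{enumerate}
Property \ref{Eb} says that moving at speed exactly $s'$ costs no entropy, even over very short times. We shall move at this speed, with $p$ delays of length $\delta/s'$.

\emph{Choosing the delays.} By \ref{Ea}, $H(\T{E}(1,0)\mid\T{E}(1,q))\le(q+C)\kappa\le2q\kappa$. By the chain rule, at least half of the integers $j\in[1,q/\delta]$ satisfy
\begin{equation}\label{eq:good}
H\big(\T{E}(1,(j-1)\delta)\mid\T{E}(1,j\delta)\big)\le B\delta .
\end{equation}
Taking every $(d/\delta)$th of them gives at least $q/2d=2p$ integers. So we may choose $j_0<\dots<j_p$ satisfying \eqref{eq:good}, with consecutive differences at least $d/\delta$. Put
\[
t_i=(j_i+i)\delta/s',\qquad\T{G}_i=\T{E}(a^{t_i},j_i\delta).
\]
By \ref{Eb}, $\T{G}_0\subseteq\T{E}(1,0)$ and $\T{E}(a^T,q)\subseteq\T{G}_p$.

\emph{The cost of one delay.} Fix $i<p$ and let $t'=t_{i+1}-\delta/s'$, so that $s'(t'-t_i)=(j_{i+1}-j_i)\delta$. Set
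\begin{align*}
\T{A}_1&=\T{G}_i,&\T{A}_0&=\T{E}(a^{t_i},(j_i-1)\delta),\\
\T{B}_1&=\T{E}(a^{t'},j_{i+1}\delta),&\T{B}_0&=\T{E}(a^{t'},(j_{i+1}-1)\delta).
\end{align*}
By \ref{Ea} and \ref{Eb}, the hypotheses of Lemma~\ref{lem:overlap} hold and $\T{G}_{i+1}\subseteq\T{B}_0$. By \ref{Ec} and \eqref{eq:good}, $\Ex J\le2B\delta$ and $\Ex J'\le B\delta$.

Again by \ref{Ec}, the functions $J\circ a^{-t_i}$ and $J'\circ a^{-t'}$ are $K$-invariant. Also $t'-t_i\ge d/s'\ge t_\zeta$. So if $D$ is an event defined by $J$, and $D'$ an event defined by $J'$, then \ref{F3} and ergodicity give
\[
\Pr(D\cap D')\le\Pr(D)\Pr(D')+\zeta\big(\Pr(D)+\Pr(D')\big).
\]
Apply this to $D=\{J>u\}$ and $D'=\{J'>u,\ J'\ge1\}$, and integrate over $u>0$. We obtain
\[
\Ex\big[\min(J,J')1_{\{J'\ge1\}}\big]\le\Ex J\cdot\Pr(J'\ge1)+\zeta(\Ex J+\Ex J')\le2B^2\delta^2+3\zeta B\delta .
\]
Lemma~\ref{lem:overlap} and \eqref{eq:constants} now give $H(\T{G}_{i+1}\mid\T{G}_i)\le\eta\delta/4$. Summing over $i$ and using \ref{Ea},
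\[
H\big(\T{F}(a^T,q)\mid\T{F}(1,0)\big)\le C\kappa+p\eta\delta/4\le p\eta\delta/2\le\eta(sT-q).
\]
This proves \eqref{eq:ergodic}.

\emph{The general case.} Let $\nu$ be as in the proposition, and let $\T{I}$ be the $\sigma$-algebra of $G_1$-invariant sets. The sequence $\T{F}_j=\T{F}(a^{jT},jq)$, $j\in\Z$, is stationary under $\sigma^qa^T$. Hence
\[
\limsup_{n\to\infty}\frac1nH_\nu(\T{F}_n\mid\T{F}_0)\le H_\nu\Big(\T{F}_1\ \Big|\ \bigvee_{j\le0}\T{F}_j\Big).
\]
We claim that $\T{I}\subseteq\bigvee_{j\le0}\T{F}_j$. Approximate an invariant function $f$ in $L^2$ by a function $f_0$ measurable for some $\T{F}(1,-u)$. Then $f_0\circ a^{-jT}$ approximates $f$ equally well, and it is $\T{F}_{-j}$-measurable once $jq\ge u$. This proves the claim. The right side above is therefore at most $H_\nu(\T{F}_1\mid\T{F}_0\vee\T{I})$. This is the average of the left side of \eqref{eq:ergodic} over the ergodic components of $\nu$, and the proposition follows.
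\end{proof}

\begin{Remark}
The proof uses delays much shorter than the time the front needs to advance by one symbol. No such delays exist in a group over a non-archimedean field. There the proposition fails, as linear cellular automata show.
\end{Remark}

\section{The speed is zero}\label{sec:zero}

We return to the measure $m$ of Proposition~\ref{prop:front}.

\subsection{Tracing the front}

\begin{proposition}\label{prop:trace}
The measure $m$ is traceable by $(a^t)$.
\end{proposition}
\begin{proof}
Regard $m$ as an element of $\T{M}(Y)$ and put $m_i=\sigma^im$. Choose a sequence of integers $N\to\infty$ along which the averages
\[
\frac1N\sum_{0\le i<N}m_{-i}\qquad\text{and}\qquad\frac1N\sum_{0\le i<N}m_i
\]
converge, to $\nu^-$ and $\nu^+$ respectively. The limits are $\sigma$-invariant. The actions of $a^1$ on $\Omega\times Y$ and on $\Omega\times Z$ differ by a bounded power of $\sigma$, so the first action moves these averages by $O(1/N)$ in total variation. Hence $\nu^\pm$ are $a^1$-invariant, and by Corollary~\ref{cor:bulk} they are $G_1$-invariant.

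Fix $\eta>0$. Take $(T,q)$ from Proposition~\ref{prop:edge}, replace it by a large integer multiple, and put $n=\lfloor(sT-q)/2\rfloor$ and $S=a^T$. By that proposition and \eqref{eq:L1}, we may assume that $n\ge1$ and
\[
H_{\nu^-}\big(\T{F}(S,q)\mid\T{F}(1,0)\big)\le3\eta n,\qquad\kappa\int\big(q+n-\beta(S,\xi)\big)^+dm(\xi)\le\eta n .
\]
Let $R$ bound the ranges of the elements $c(S,\omega)$, and define
\[
\Phi(\nu)=H_\nu\big((c(S,\omega)y)_{[q,R]}\mid\omega,\ y_{[0,w]}\big).
\]
Here $w\ge\max(2R,n)$ is chosen, by martingale convergence, so large that $\Phi(\nu^-)\le4\eta n$.

Write $\xi=(\omega,z)$ and $S\xi=(S\omega,z')$. We claim that, for $i\ge0$,
\begin{equation}\label{eq:step}
H_m\big(z'_{[-i-n,0]}\mid\omega,\ z_{[-i,w]},\ z_{[-w,w]}\big)\le\Phi(m_{-i})+\eta n .
\end{equation}
Indeed, the given data determine $\beta=\beta(S,\xi)$. The word to be found is the restriction of $c(S,\omega)z$ to $[-i-n+\beta,\beta]$. Its symbols in positions at least $-i+R$ are determined. Those in positions $[-i+q,-i+R]$ have conditional entropy at most $\Phi(m_{-i})$. At most $(q+n-\beta)^+$ symbols remain, and the claim follows.

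Let $M=\lceil N/n\rceil$ and $0\le u<n$. The partition $P_w^{S,N}$ determines the symbols of $S^{j}\xi$ in positions $[-w,w]$ for all $|j|\le M$. In particular it determines those of $S^{-M}\xi$ in positions $[-u,0]$. Apply \eqref{eq:step} to $S^{j-M}\xi$ with $i=u+jn$, for $j=0,\dots,M-1$ in turn. This gives
\[
H_m\big(z_{[-N,0]}\mid\omega,P_w^{S,N}\big)\le\sum_{0\le j<M}\big(\Phi(m_{-u-jn})+\eta n\big).
\]
Average over $u$. Since $\Phi$ is concave, the left side is at most
\[
M\Big(\Phi\Big(\frac1{Mn}\sum_{0\le i<Mn}m_{-i}\Big)+\eta n\Big).
\]
Since $\Phi$ is upper semicontinuous, this is at most $(5\eta+o(1))N$ along the chosen sequence.

The word $z_{[0,N]}$ is treated in the same way in the mirror, with $\nu^+$ and $S^{-1}$ in place of $\nu^-$ and $S$. We choose $T$, $q$ and $w$ large enough for both halves. The displacement of the front in the mirror is $-\beta(S^{-1},\cdot)$, which has the same law as $\beta(S,\cdot)$. The argument used only this law and the fact that the displacement is determined by $\omega$ and $z_{[-w,w]}$. Thus $H_m(P_N\mid\omega,P_w^{S,N})\le(10\eta+o(1))N$ along the sequence.
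\end{proof}

\begin{corollary}\label{cor:Linv}
The measure $m$ is $L$-invariant.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:stiff} to $\mu_L$, whose support generates $L$.
\end{proof}

\subsection{Invariant functions}

Let $\T{J}$ be the $\sigma$-algebra of $L$-invariant subsets of $(\Omega\times Z,m)$. It is preserved by the flow $(a^t)$. By \ref{F1} it is independent of $\omega$.

\begin{proposition}\label{prop:invariant}
Every $\T{J}$-measurable function is $(a^t)$-invariant.
\end{proposition}
\begin{proof}
Call a function \emph{local} if it is bounded and depends only on $\omega$ and some $P_i$. Local functions are dense in $L^2(m)$. If $f_0$ is local and $\varphi\in C_c^\infty(\R)$, then $f=\int\varphi(t)\,f_0\circ a^t\,dt$ is local. Moreover $F=\Ex[f\mid\T{J}]$ has a version for which $t\mapsto F(a^t\xi)$ is smooth, with uniformly bounded second derivative. The real functions $F$ so obtained are dense in the real space $L^2(\T{J})$.

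Suppose the proposition is false. Then for one such $F$ there are $\alpha>0$ and a set $D\in\T{J}$ of positive measure on which the derivative of $F$ along the flow has modulus at least $\alpha$. Let $f$ depend on $\omega$ and $P_i$, and take $R$ as in \eqref{eq:window} for the support of $\mu_L$. For large $N$ put
\[
n=\lfloor(N-i)/R\rfloor,\qquad\theta=2^{-\lambda n/4},\qquad F_n=\int f\circ l\ d\mu_L^{*n}(l).
\]
The function $F_n$ depends only on $\omega$ and $P_N$, and $\|F_n-F\|_2=O(\theta^4)$ by \ref{F2}.

Let $\xi$ have law $m$, and let $\tau$ be independent of $\xi$ and uniform on $\{j\theta^2:j\in\Z,\ 0\le j<1/\theta\}$. Put $\xi'=a^\tau\xi$. It has law $m$, and we write $\omega'$ for its first coordinate. Let $\T{U}$ be generated by $\omega'$ and the $\T{J}$-measurable functions of $\xi$. Since $\T{J}$ is independent of $\omega$ and Haar measure is invariant, $\tau$ is independent of $\T{U}$. We estimate $I(\tau;P_N(\xi')\mid\T{U})$ in two ways.

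\emph{Lower bound.} The numbers $F(a^{j\theta^2}\xi)$ are $\T{U}$-measurable. When $\xi\in D$ and $N$ is large, they are at least $\alpha\theta^2/2$ apart. With probability $1-o(1)$ we have $|F_n(\xi')-F(\xi')|\le\theta^3$. So $\tau$ can be recovered from $\T{U}$ and $P_N(\xi')$ with probability at least $m(D)-o(1)$. By Fano's inequality,
\begin{equation}\label{eq:fano}
I(\tau;P_N(\xi')\mid\T{U})\ge(m(D)-o(1))\log(1/\theta)=\Big(\frac{\lambda\,m(D)}{4R}-o(1)\Big)N .
\end{equation}

\emph{Upper bound.} Fix $\eta>0$, and take $S=a^T$ and $w$ from the definition of traceability. Put $h_0=h_m(P_w\mid\omega,\T{J})$. Given $\tau$, the algebra $\T{U}$ is the one generated by $\omega'$ and the $\T{J}$-measurable functions of $\xi'$. Hence
\[
H(P_w^{S,N}(\xi')\mid\T{U},\tau)=H_m(P_w^{S,N}\mid\omega,\T{J})\ge(2N+1)h_0 .
\]
Choose $j$ and a finite $\T{J}$-measurable partition $Q$ with $H_m(P_w^{S,j}\mid\omega,Q)\le(2j+1)(h_0+\eta)$. As $\tau\le\theta\to0$, we have $Q(\xi)=Q(\xi')$ with probability $1-o(1)$. Therefore
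\[
H(P_w^{S,j}(\xi')\mid\T{U})\le(2j+1)(h_0+\eta)+o(1).
\]
The map $(\xi,\tau)\mapsto(S\xi,\tau)$ preserves the joint law and the algebra $\T{U}$. So subadditivity gives $H(P_w^{S,N}(\xi')\mid\T{U})\le(2N+1)(h_0+\eta)+o(N)$. It follows that
\begin{align*}
I(\tau;P_N(\xi')\mid\T{U})&\le H_m(P_N\mid\omega,P_w^{S,N})+I(\tau;P_w^{S,N}(\xi')\mid\T{U})\\
&\le3\eta N+o(N)
\end{align*}
along a sequence of values of $N$. For small $\eta$ this contradicts \eqref{eq:fano}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:speed}]
By Corollary~\ref{cor:Linv} and \ref{F2}, there is a real function $\phi\in L^2(m)$ with $\beta(l,\cdot)=\phi\circ l-\phi$ for all $l\in L$. Put
\[
\psi_t=\beta(a^t,\cdot)-\phi\circ a^t+\phi .
\]
By \eqref{eq:commute}, $\psi_t$ is $L$-invariant. By Proposition~\ref{prop:invariant} it is $(a^t)$-invariant, and so the cocycle identity becomes $\psi_{t+u}=\psi_t+\psi_u$.

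Since $\beta$ takes integer values, $e^{2\pi i\phi}$ is also $L$-invariant, and hence $(a^t)$-invariant. It follows that each $\psi_t$ takes integer values. Thus $\psi_1=j\psi_{1/j}$ is almost everywhere divisible by every positive integer $j$, and so $\psi_1=0$. But $\int\psi_1\,dm=s>0$, a contradiction.
\end{proof}

\section{Finite images and embeddings}\label{sec:finite}

\begin{lemma}\label{lem:sublinear}
We have $\rho(\gamma)=o(|\gamma|)$ as $|\gamma|\to\infty$.
\end{lemma}
\begin{proof}
Theorem~\ref{thm:speed} applies to each factor of $G$. We have $\gamma=c(\gamma,\Gamma)$, and the displacement of each component of $\gamma$ in its symmetric space is $O(|\gamma|)$. So \eqref{eq:speed} and the cocycle identity show that $r(\gamma)$ and $\rev{r}(\gamma)$ are at most $o(|\gamma|)$.

Given $\varepsilon>0$, choose positive integers $j$ and $e\le\varepsilon j$ such that $r(\gamma),\rev{r}(\gamma)\le e$ whenever $|\gamma|\le j$. By \eqref{eq:halfline} and compactness there is $R\ge e$ such that, for these $\gamma$, the symbol $(\gamma x)_0$ is determined by $x_{[-e,R]}$ and also by $x_{[-R,e]}$. Use the first window at negative positions and the second at the others. We find that $x_{[-n,n]}$ determines $(\gamma x)_{[-n+e,n-e]}$ for all $n\ge R$. Iterating gives $\rho(\gamma)\le R+e\lceil|\gamma|/j\rceil$ for every $\gamma\in\Gamma$.
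\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An \emph{$n$-cylinder} is a cell of the partition of $Y$ according to the symbols in positions $[-n,n]$. Consider the Hilbert space of families $(b_{n,E})$, indexed by $n\ge0$ and the $n$-cylinders $E$, with squared norm $\sum4^n|b_{n,E}|^2$. The map sending such a family to $\sum b_{n,E}1_E$ is bounded into $C(Y)$, by the Cauchy--Schwarz inequality. Let $\T{H}$ be its image with the quotient norm. This is a Hilbert space, continuously included in $C(Y)$.

If $\rho(\gamma)=R$, then $\gamma$ maps an $n$-cylinder to a union of at most $2^{4R\kappa}$ of the $(n+R)$-cylinders. Distinct $n$-cylinders have disjoint images. Hence $f\mapsto f\circ\gamma^{-1}$ preserves $\T{H}$ and has norm at most $2^{(1+2\kappa)R}$. By Lemma~\ref{lem:sublinear}, this representation satisfies the hypothesis of \ref{F4}.

Let $\theta=2^{-\kappa-2}$. The function
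\[
f(x,x')=\sum_{n\ge0}\theta^n\,1_{\{x_{[-n,n]}\ne x'_{[-n,n]}\}}
\]
lies in $\T{H}$. So the averages $f_n=\int f\circ\gamma^{-1}d\mu_n(\gamma)$ converge uniformly, and exponentially fast, to a continuous $\Gamma$-invariant function $f_\infty$. This function vanishes on the diagonal. If $x$ and $x'$ differ within $[-j,j]$, then $\gamma^{-1}x$ and $\gamma^{-1}x'$ differ within distance $j+\rho(\gamma)$ of the origin. Hence $f_n(x,x')\ge\theta^{j+o(n)}$. Comparing this with the exponential rate of convergence, we see that $f_\infty(x,x')>0$.

By compactness, $f_\infty$ has a positive minimum on the set $\{x_0\ne x'_0\}$. By uniform continuity there is $R$ such that $f_\infty$ is less than this minimum on all pairs agreeing on $[-R,R]$. Since $f_\infty$ is invariant, every $\gamma\in\Gamma$ has range at most $R$. Only finitely many automorphisms of $X$ have range at most $R$.
\end{proof}

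\begin{proof}[Proof of Theorem~\ref{thm:SL}]
Let $\alpha=2\cos(2\pi/7)$. The field $\mathbb{Q}(\alpha)$ is a totally real cubic field with ring of integers $\Z[\alpha]$, and exactly one conjugate of $\alpha$ is positive. The quadratic form
\[
Q=x_1^2+x_2^2+x_3^2+\alpha(x_4^2+x_5^2)
\]
therefore has signatures $(5,0)$, $(3,2)$ and $(3,2)$ at the three real places. By the theorem of Borel and Harish-Chandra and the Godement criterion (see \cite{Morris}), a finite index subgroup $\Gamma$ of $\mathrm{SO}(Q;\Z[\alpha])$ is an irreducible cocompact lattice in $\mathrm{SO}(3,2)^\circ\times\mathrm{SO}(3,2)^\circ$. Its action on $\Z[\alpha]^5\cong\Z^{15}$ embeds it in $\SL_{15}(\Z)\le\SL_N(\Z)$.

The group $\Gamma\cap\Lambda$ is again such a lattice. By Theorem~\ref{thm:main}, any homomorphism $\Lambda\to\aut{X}$ has finite image on it, and so has infinite kernel. By the Margulis normal subgroup theorem \cite{Margulis}, the kernel has finite index in $\Lambda$.
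\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Ln}]
The group $\Delta$ has property (T), so it is finitely generated and has finite abelianisation. By \cite[Theorem 1.1]{Olukoya}, $\T{L}_n$ has a normal subgroup $\T{K}_n$, with abelian quotient, which is isomorphic to the inert subgroup of $\aut{X_n^{\Z},\sigma_n}$. A finite index subgroup of $\Delta$ maps into $\T{K}_n$, and Theorem~\ref{thm:SL} or Theorem~\ref{thm:main} applies to it. A finitely generated subgroup of the stabilised automorphism group lies in some $\aut{X,\sigma^j}$, and $(X,\sigma^j)$ is conjugate to a subshift.
\end{proof}

We use cocompactness to find a fastest front lying over Haar measure, and we use a commuting group with property (T) in Section~\ref{sec:zero}. These two requirements are the source of the bound $N\ge15$. We also rely on $\Gamma$ commuting with the shift, which is not available for general elements of $\mathrm{Out}(G_{n,r})$. This leaves the following questions.

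\begin{enumerate}[label={\bfseries Q.\arabic*}]
\item Does Theorem~\ref{thm:SL} hold for $3\le N\le14$? More generally, does Theorem~\ref{thm:main} hold for every irreducible lattice in a real semisimple group of rank at least $2$?
\item Does $\mathrm{Out}(G_{n,r})$ contain $\SL_N(\Z)$ for every $N$?
\end{enumerate}

\end{document}
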